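# Universality for the space of codimension one foliations on projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $n\ge 3$. We prove that every affine scheme of finite type over $\mathbb Q$ occurs, up to free parameters, as an open subscheme of the space of codimension one foliations of degree $d$ on $\mathbb P^n$, for all large $d$. Hence the irreducible components of these spaces realize every stable birational type over $\overline{\mathbb Q}$. They need not be unirational or defined over $\mathbb Q$. Every singularity over $\mathbb Q$ occurs, even at foliations whose non-Kupka singularities have codimension at least three. This disproves a conjecture of da Costa, Lizarbe and Pereira. The main tool is a scheme-theoretic stability theorem for branched pull-backs of plane foliations.

## 1. Introduction

Let $R=\sum z_i\partial_{z_i}$ be the radial field on $\mathbb C^{n+1}$. A polynomial 1-form $\omega$ is *projective of degree $k$* if $L_R\omega=k\omega$ and $i_R\omega=0$. The space $\mathrm{Fol}_d(\mathbb P^n)$ is the scheme of classes $[\omega]$ of projective forms of degree $d+2$ such that
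$$\omega\wedge d\omega=0,\qquad \operatorname{codim}\{\omega=0\}\ge2 .$$
It is defined over $\mathbb Q$. By its *components* we mean its irreducible components over $\mathbb C$. A zero of $\omega$ is a *Kupka singularity* if $d\omega\neq0$ there.

A central problem of the subject, and the one that motivates [CS], is to describe and classify the components of $\mathrm{Fol}_d(\mathbb P^n)$ for $n\geq 3$.

### Previous results

The components are classified for $d\le1$ by Jouanolou [Jo] and for $d=2$ by Cerveau and Lins Neto [CL]. For $d=3$, da Costa, Lizarbe and Pereira [CLP] classified the 18 components whose general member has no rational first integral. They also found the first generically non-reduced components.

In arbitrary degree, the known components include:

- rational and logarithmic components [GL, CA];
- components arising from Lie algebra actions [CCGL, CP];
- generic pull-backs from $\mathbb P^2$ [CLE];
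- pull-backs branched over three invariant lines [CS];
- generic pull-backs from weighted projective spaces, for $n\ge4$ [GMQV].

To my knowledge, every component described so far is unirational. On the local structure, [CLP, Conjecture 6.1] predicts that a foliation whose non-Kupka singularities have codimension at least three is a smooth point of the space of foliations.

### New results

**Theorem A.** *Let $n\ge3$ and let $X$ be a nonempty affine scheme of finite type over $\mathbb Q$. For every sufficiently large $d$ there are an open subscheme $U\subset \mathrm{Fol}_d(\mathbb P^n)$ and a smooth surjective morphism $\pi:U\to X$, both defined over $\mathbb Q$, with the following properties.*

1. *The geometric fibres of $\pi$ are irreducible, and $U$ is covered by open sets that are $X$-isomorphic to open subschemes of some $X\times\mathbb A^r$.*
2. *Every fibre over $X(\mathbb C)$ contains foliations whose non-Kupka singularities have codimension at least three.*

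**Corollary B.** *Fix $n\geq3$. Each statement below holds for all $d$ large enough in terms of the given data.*

1. *Given an irreducible variety $V$ over $\overline{\mathbb Q}$, some component of $\mathrm{Fol}_d(\mathbb P^n)$ is birational to $V_{\mathbb C}\times\mathbb P^r$ for some $r$. In particular, there are components that are not unirational.*
2. *Given a number field $K\subset\mathbb C$, some component has field of definition $K$.*
3. *Given $X$ of finite type over $\mathbb Q$ and $x\in X(\mathbb C)$, there is a foliation $\mathcal F$, whose non-Kupka singularities have codimension at least three, such that*
$$\widehat{\mathcal O}_{\mathrm{Fol}_d(\mathbb P^n)_{\mathbb C},\mathcal F}\cong\widehat{\mathcal O}_{X_{\mathbb C},x}[[t_1,\dots,t_r]].$$
*In particular, Conjecture 6.1 of [CLP] is false for every $n\ge3$.*

Statement 1 is optimal, since every component is defined over $\overline{\mathbb Q}$. Thus a list of the components in all degrees, even on $\mathbb P^3$, would contain every variety over $\overline{\mathbb Q}$ up to stable birational equivalence. By statement 2, $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on the set of components of $\bigsqcup_d\mathrm{Fol}_d(\mathbb P^n)$. Statement 3 is Murphy's law in the sense of Vakil [Va], in characteristic zero.

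### Method

Costa e Silva [CS] pulls back a plane foliation by a map branched over three invariant lines. We branch over an arbitrary arrangement of invariant lines. Theorem 2.2 shows that every infinitesimal deformation of the pull-back is again a pull-back. Its proof needs no normal form for the foliation at the base points of the map. Section 4 shows that the branching and the incidences of the lines also persist. Mnëv's universality theorem then gives Theorem A.

The idea of transferring Mnëv's theorem to another moduli space by branching comes from [Va]. Passing from vanishing periods to a polynomial primitive is a method going back to Ilyashenko [Il]; see also [Ga]. The splitting of a first-order deformation into a variation of the map and a variation of the plane foliation is as in [GMQV].

Throughout, $n\ge3$. An *Artin ring* is a local Artinian $\mathbb C$-algebra with residue field $\mathbb C$. A *small extension* is a surjection $\Lambda'\to\Lambda$ of such rings with one-dimensional kernel $\mathbb C\varepsilon$.

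## 2. Stability of branched pull-backs

### 2.1. Statement

Let $S=\mathbb C[z_0,\dots,z_n]$ and $T=\mathbb C[y_0,y_1,y_2]$. Grade $T$ by $\deg y_i=\nu_i>0$, and put $E=\sum\nu_iy_i\partial_{y_i}$. Let
$$\varphi=(P_0,P_1,P_2):\mathbb C^{n+1}\to\mathbb C^3,$$
where $P_i$ is homogeneous of degree $\nu_i$.

Let $\alpha=\sum A_i\,dy_i$ be a polynomial form with $L_E\alpha=k\alpha$ and $i_E\alpha=0$. Such a form is integrable, even with coefficients in an Artin ring, because $i_E(\alpha\wedge d\alpha)=0$ and $i_E$ is injective on 3-forms. Put $J=(A_0,A_1,A_2)\subset T$.

An *adapted chart* at $q\in V(J)\setminus\{0\}$ is a system of holomorphic coordinates $(s,u,v)$ centred at $q$ in which
$$E=\partial_s,\qquad \alpha=e^{ks}(\lambda u\,dv-\mu v\,du).$$
Here $\lambda,\mu$ are functions of $(u,v)$ with $\lambda(0)\mu(0)\neq0$ and $\mu(0)/\lambda(0)\notin\mathbb Q_{<0}$.

**Definition 2.1.** The pair $(\varphi,\alpha)$ is *tame* if the following hold.

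- **(T1)** $P_0,P_1,P_2$ is a regular sequence. Every fibre $\varphi^{-1}(q)$ with $q\ne0$ is connected and contains a point where $\varphi$ is a submersion.
- **(T2)** $V(J)$ has codimension two. Every irreducible component of $\varphi^{-1}(V(J))$ contains a point $z$ with $\varphi(z)\ne0$ near which
$$\varphi(s,x_1,x_2,w)=(s,x_1^{a_1},x_2^{a_2}),\qquad a_1,a_2\geq 1,$$
for some coordinates centred at $z$ and some adapted chart at $\varphi(z)$.
- **(T3)** In some adapted chart, $\mu(0)/\lambda(0)\notin\mathbb Q$ and the surface germ $\{v=0\}$ is Zariski dense in $\mathbb C^3$.

Write $\varphi^*\alpha=D\omega$, where $D\in S$ and the coefficients of $\omega$ have no common factor. Deformations of $\varphi,\alpha,D,\omega$ are always homogeneous of the same degrees. Deformations of $\alpha$ and $\omega$ are required to be annihilated by $i_E$ and $i_R$, respectively.

**Theorem 2.2.** *Let $(\varphi,\alpha)$ be tame and let $\Lambda'\to\Lambda$ be a small extension. Let $(\varphi_\Lambda,\alpha_\Lambda,D_\Lambda,\omega_\Lambda)$ be a deformation over $\Lambda$ with $\varphi_\Lambda^*\alpha_\Lambda=D_\Lambda\omega_\Lambda$. For every integrable lift $\omega'$ of $\omega_\Lambda$ to $\Lambda'$, there are lifts $\varphi',\alpha',D'$ with*
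$$\varphi'^*\alpha'=D'\omega'.$$

### 2.2. Preliminaries

By (T1), $\varphi^*$ makes $S$ a free graded $T$-module. Choose a homogeneous basis containing $1$, and let $\rho:S\to T$ be the coefficient of $1$. We identify functions on the target with their pull-backs. A tangent vector is *vertical* if $d\varphi$ kills it.

Let $\mathrm{vol}=dy_0\wedge dy_1\wedge dy_2$, and define the homogeneous polynomial vector field $Y$ by $d\alpha=i_Y\mathrm{vol}$. Then $k\alpha=i_Ei_Y\mathrm{vol}$. So $J$ and $JS$ are codimension two ideals generated by the maximal minors of a $2\times3$ matrix. By the Hilbert–Burch theorem, $T/J$ and $S/JS$ are Cohen–Macaulay. In particular, they have no embedded primes.

In an adapted chart put
$$Z=\lambda u\,\partial_u+\mu v\,\partial_v,\qquad \tau=\partial_u(\lambda u)+\partial_v(\mu v).$$
Then $\tau(0)=\lambda(0)+\mu(0)\ne0$. Differentiating $\alpha$ gives
$$\alpha(Z)=0,\qquad i_Zd\alpha=\tau\alpha,\qquad Y=c\,(\tau E-kZ)\quad\text{with $c$ a unit}.\tag{1}$$

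We use the following standard facts on the Gauss–Manin connection ([De, II.6 and III.2], [Ka, §14]). There is a dense affine open set $V\subset\mathbb C^3\setminus V(J)$ such that:

- $\varphi$ is smooth and topologically locally trivial over $V$;
- the first relative algebraic de Rham cohomology is a vector bundle on $V$, with fibres $H^1(\varphi^{-1}(q),\mathbb C)$;
- the monodromy around each boundary component of a normal crossing compactification of $V$ is quasi-unipotent.

Consequently, if a holomorphic disc in $\mathbb C^3$ lies in $V$ except at its centre, the monodromy around its centre is quasi-unipotent. Indeed, the disc lifts to a normal crossing compactification dominating $\mathbb P^3$. There a small loop around the centre is a product of commuting boundary loops.

### 2.3. Proof of Theorem 2.2

Choose arbitrary lifts $\varphi',\alpha',D'$ and write
$$\varphi'^*\alpha'-D'\omega'=\varepsilon e.\tag{2}$$
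Here $e$ is a projective form of degree $k$ over $\mathbb C$. Put $\Omega=\varphi^*\alpha$. Both forms on the left of (2) are integrable, so
$$\Omega\wedge de+e\wedge d\Omega=0.$$
At a point where $\Omega\ne0$, define $\theta(\xi)$ for $\xi\in\ker\Omega$ by $i_\xi d\Omega=\theta(\xi)\Omega$. Contracting the last equation with $\xi_1,\xi_2\in\ker\Omega$ gives
$$de(\xi_1,\xi_2)=\theta(\xi_1)e(\xi_2)-\theta(\xi_2)e(\xi_1).\tag{3}$$
We have $\theta=0$ on vertical vectors and on lifts of $Y$, and $\theta=\tau$ on lifts of $Z$.

**Step 1: $e$ is exact on the general fibre.**

By (3), $e$ is closed on the fibres over $V$. It therefore defines an algebraic section $[e]$ of the de Rham bundle.

Work in the chart of (T3). Let $\Pi(q)=\int_{\gamma(q)}e$ be the period over a continuous family of cycles. If $\tilde Z$ lifts $Z$, then (3) gives
$$Z(\Pi)=\int_\gamma i_{\tilde Z}de=\tau\,\Pi .$$
The germ $\{v=0\}$ is not contained in $\mathbb C^3\setminus V$. So for every small $s_0\neq0$, a small punctured disc in the curve $\{s=s_0,\ v=0\}$ lies in $V$. On this disc, $\lambda u\,\partial_u\Pi=\tau\Pi$. One turn around the puncture therefore multiplies every period by
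$$\exp\bigl(2\pi i\,\mu(0)/\lambda(0)\bigr).$$
This number is not a root of unity, while the monodromy is quasi-unipotent. Hence all periods vanish on these discs.

By (T3), the union of the discs is Zariski dense, so $[e]=0$. Thus there is $h\in S\otimes_T\mathcal O(V)$ such that
$$(e-dh)\wedge dP_0\wedge dP_1\wedge dP_2=0.\tag{4}$$
Extend $\rho$ linearly over $\mathcal O(V)$. After subtracting $\rho(h)$, we may assume $\rho(h)=0$.

**Step 2: $h$ is a polynomial.**

Let $h_j\in\mathcal O(V)$ be the coefficients of $h$ in the chosen basis. It suffices to show that they have no poles on a general affine line $L\subset\mathbb C^3$. Such a line misses $0$, and $W=\varphi^{-1}(L)$ is smooth by Kleiman's transversality theorem.

Fix $q\in L$ and a linear coordinate $t$ on $L$ centred at $q$. Take a log resolution $\widetilde W\to W$ of the fibre $\{t=0\}$. By (T1), the resulting simple normal crossing fibre is connected and has a component $C_0$ of multiplicity one.

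By (4), the derivative of $h$ along any local holomorphic vector field on $\widetilde W$ that kills $t$ is holomorphic. At a general point of $C_0$, the polar part of $h$ in $t$ therefore has constant coefficients. Call this polar part $\kappa(t)$. Then $h-\kappa(t)$ has no pole along $C_0$.

Suppose that $h-\kappa(t)$ has no pole along a component $C$, and let $C'$ be a component meeting $C$. At a general point of $C\cap C'$, choose coordinates with
$$t=x^ay^{a'},\qquad C=\{y=0\},\qquad C'=\{x=0\}.$$
The field $a'x\partial_x-ay\partial_y$ kills $t$ and multiplies $x^iy^j$ by $a'i-aj$. This is nonzero when $i<0\le j$. So no such monomial occurs in the Laurent expansion of $h-\kappa(t)$, and there is no pole along $C'$.

By connectedness, $h-\kappa(t)$ is regular along the whole fibre. It thus lies in $S\otimes_T\mathcal O_{L,q}$. Hence every $h_j|_L$, except possibly the coefficient of $1$, is regular at $q$. The coefficient of $1$ is zero.

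So $h\in S$. Taking its component of degree $k$, we may assume that $h$ is homogeneous of degree $k$.

**Step 3: the remaining component of $e$.**

Where $\varphi$ is a submersion, put
$$b=(e-dh)(\tilde Y),$$
with $\tilde Y$ a local lift of $Y$. By (4), $b$ does not depend on the lift. If $\xi$ is a vertical field, then $[\xi,\tilde Y]$ is vertical, so (3) gives $\xi(b)=de(\xi,\tilde Y)=0$.

The general fibre is smooth and connected, so $b$ is a rational function on $\mathbb C^3$. By (T1) it is regular away from $0$. Thus $b\in T$, and $b$ is homogeneous of degree $k+\deg Y$, where $\deg Y=k-\sum\nu_i$.

**Step 4: $h\in JS$ and $b\in J$.**

Let $z$ be a point as in (T2), with analytic local ring $\mathcal O$. Put
$$I=J\mathcal O=(x_1^{a_1},x_2^{a_2}),\qquad \tilde Z=\frac{\lambda}{a_1}x_1\partial_{x_1}+\frac{\mu}{a_2}x_2\partial_{x_2}.$$
Then $\tilde Z$ lifts $Z$, and
$$\omega=\text{unit}\cdot i_{\tilde Z}(dx_1\wedge dx_2).\tag{5}$$

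We first show that
$$e(\tilde Z)\in I.\tag{6}$$
The field $\xi'=\omega'(\partial_{x_2})\partial_{x_1}-\omega'(\partial_{x_1})\partial_{x_2}$ is killed by $\omega'$. Its reduction $\xi$ over $\mathbb C$ is a unit times $\tilde Z$.

Suppose, say, that $P_0(z)\ne0$. Using $i_E\alpha'=0$ to eliminate $A_0'$, write
$$\varphi'^*\alpha'=F_1'\gamma_1'+F_2'\gamma_2',\qquad F_j'=A_j'\circ\varphi',$$
with holomorphic 1-forms $\gamma'_j$ over $\Lambda'$. The reductions $F_1,F_2$ generate $I$, so they form a regular sequence. By flatness, the images of $F'_1,F'_2$ in $\mathcal O\otimes\Lambda$ also form a regular sequence.

Evaluating (2) on $\xi'$ gives
$$F_1'\gamma_1'(\xi')+F_2'\gamma_2'(\xi')=\varepsilon\,e(\xi).$$
Modulo $\varepsilon$, this relation is a multiple of the Koszul relation. Hence
$$(\gamma_1'(\xi'),\gamma_2'(\xi'))=g'\,(F_2',-F_1')+\varepsilon(r_1,r_2)$$
for some $g'\in\mathcal O\otimes\Lambda'$ and $r_1,r_2\in\mathcal O$. Therefore $e(\xi)=F_1r_1+F_2r_2\in I$, which proves (6).

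Since $R$ lifts $E$, formula (1) gives
$$b=ck\bigl(\tilde Zh-\tau h-e(\tilde Z)\bigr).$$
Put $h_0=-b/(ck\tau)$. This is a function on the target, so $\tilde Zh_0\in I$. Together with (6), this yields
$$(\tilde Z-\tau)(h-h_0)\in I .$$
The $\mathbb C\{s,w\}$-module $\mathcal O/I$ is free on the monomials $x_1^ix_2^j$ with $i<a_1$ and $j<a_2$. The operator $\tilde Z-\tau$ is diagonal in this basis, with eigenvalues
$$\Bigl(\frac i{a_1}-1\Bigr)\lambda(0)+\Bigl(\frac j{a_2}-1\Bigr)\mu(0).$$
They are nonzero because $\mu(0)/\lambda(0)\notin\mathbb Q_{<0}$. Hence
$$ck\tau\,h+b\in I.\tag{7}$$

By (1), $Y(y_i)\equiv c\tau\nu_iy_i \pmod I$. So the polynomial
$$k\,Y(y_i)\,h+\nu_iy_i\,b\in S$$
lies in $J\mathcal O$. This holds at a point of every component of $V(JS)$. As $JS$ has no embedded primes, the polynomial lies in $JS$.

Apply $\rho$. Since $\rho(h)=0$, we get $y_ib\in J$ for $i=0,1,2$. As $J$ has no embedded primes, $b\in J$. Now (7) gives $h\in J\mathcal O$ at each chosen point, so $h\in JS$.

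**Step 5: correction of the lifts.**

Write $h=\sum A_iG_i$ with $G_i\in S$ homogeneous of degree $\nu_i$. Write $b=\alpha(\Xi)$, where $\Xi$ is a homogeneous polynomial vector field on $\mathbb C^3$ of the same degree as $Y$. The form $\beta=-\frac1k\,i_Ei_\Xi\mathrm{vol}$ has degree $k$ and satisfies $\beta(E)=0$ and $\beta(Y)=b$.

By Cartan's formula, the first variation of $\varphi^*\alpha$ in the direction $(G,\beta)$ is
$$e_1=dh+\sum_iG_i\,\varphi^*(i_{\partial_{y_i}}d\alpha)+\varphi^*\beta .$$
The forms $e$ and $e_1$ agree on vertical vectors and on $\tilde Y$, and both kill $R$. These vectors span $\ker\omega$ at a general point. Since the coefficients of $\omega$ are coprime, $e-e_1=g\omega$ for a homogeneous polynomial $g$. By (2),
$$(\varphi'-\varepsilon G)^*(\alpha'-\varepsilon\beta)=(D'+\varepsilon g)\,\omega'.\qquad\blacksquare$$

## 3. Pull-backs branched over a line arrangement

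### 3.1. The parameter space

We use Mnëv's universality theorem [Mn] in Lafforgue's scheme-theoretic form [La, Theorem I.14]; see also [Car, Theorem 5.3]. We state it over $\mathbb Q$ and for lines, and we take the quotient by $\mathrm{PGL}_3$ by fixing a projective frame.

**Theorem (Mnëv, Lafforgue).** *Let $X$ be an affine scheme of finite type over $\mathbb Q$. There are $N\geq4$ and a set $\mathcal C$ of triples in $\{1,\dots,N\}$ with the following property. Let $\mathcal R$ be the scheme of $N$-tuples of distinct lines $(\ell_1,\dots,\ell_N)$ in $\mathbb P^2$ such that*

- *$\ell_1,\dots,\ell_4$ have equations $y_0,\ y_1,\ y_2,\ y_0+y_1+y_2$;*
- *$\det(\ell_i,\ell_j,\ell_l)$ is zero for triples in $\mathcal C$ and invertible for all other triples.*

*Then $\mathcal R$ is isomorphic to an open subscheme of some $X\times\mathbb A^r$ that surjects onto $X$.*

We use the same letter for a line or hyperplane and for its equation. Let $\mathcal H$ be the variety of $N$-tuples $(H_1,\dots,H_N)$ of hyperplanes of $\mathbb P^n$ in general position, and put $\Sigma=\mathcal R\times\mathcal H$. Fix pairwise coprime integers $m_1,\dots,m_N\geq2$. For $\sigma=(\ell_i,H_i)_i\in\Sigma$, define
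$$\mathcal A_\sigma=\{\alpha\in H^0(\mathbb P^2,\Omega^1(\delta+2)) : \alpha\text{ pulls back to }0\text{ on each }\ell_i\},$$
$$\mathcal P_\sigma=\{P\in H^0(\mathbb P^n,\mathcal O(\nu))^{3} : H_i^{m_i}\text{ divides }\ell_i(P)\text{ for each }i\}.$$
Over any base ring, we call a line *invariant* by $\alpha$ if $\alpha$ pulls back to zero on it.

These spaces consist of the sections of twists of the sheaves
$$\mathcal K=\ker\Bigl(\Omega^1_{\mathbb P^2}\to\bigoplus_i\Omega^1_{\ell_i}\Bigr),\qquad \mathcal Q=\ker\Bigl(\mathcal O_{\mathbb P^n}^3\xrightarrow{(\ell_i)}\bigoplus_i\mathcal O_{\mathbb P^n}/(H_i^{m_i})\Bigr).$$
We form these sheaves relative to $\mathcal R$ and $\Sigma$ respectively, choosing equations locally on the base.

**Lemma 3.1.** *For $\delta\ge\delta_0(\mathcal R)$ and $\nu\geq\nu_0(\mathcal R,n,m_1,\dots,m_N)$, the spaces $\mathcal A_\sigma$ and $\mathcal P_\sigma$ form vector bundles $\mathcal A$ and $\mathcal P$ on $\Sigma$, compatibly with arbitrary base change. For $\sigma\in\Sigma(\mathbb C)$, they surject onto $\mathcal K_\sigma/\mathfrak m_p^2\mathcal K_\sigma$ and $\mathcal Q_\sigma/\mathfrak m_z^2\mathcal Q_\sigma$, respectively, at all points $p$ and $z$.*

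*Proof.* The sources and targets of the two maps are flat over the base. We check that their cokernels are flat too. This can be done over $\mathbb C$.

The first map is surjective near a point lying on at most one line. At a point lying on several lines, the equations of $\mathcal R$ force those lines to pass through a common section. In affine coordinates centred on this section, the lines are $v=t_iu$, with the differences $t_i-t_j$ invertible. The map is graded. On forms with coefficients of degree $j$, its image is the column span of $(t_i^{\,l})_{0\le l\le j+1}$. By Vandermonde's formula, the cokernel is locally free over the base.

For the second map, work near a point lying on $H_i$ exactly for $i\in I$. Include these $H_i$ in a system of affine coordinates. The map decomposes according to monomials in these coordinates. Each summand is a map $(\ell_i)_{i\in I'}:\mathcal O_\Sigma^3\to\mathcal O_\Sigma^{I'}$ with $I'\subset I$. By the definition of $\mathcal R$, it has locally free cokernel.

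Hence $\mathcal K$ and $\mathcal Q$ are flat and commute with base change. Relative Serre vanishing gives the first assertion. We may also assume that $\mathcal K(\delta+1)$ and $\mathcal Q(\nu-1)$ are globally generated on every fibre. Multiplying their sections by linear forms gives the second assertion. ∎

From now on we also assume $\delta\ge N+2$ and $\nu>\max m_i$. We apply Section 2 with $\nu_0=\nu_1=\nu_2=\nu$ and $k=\nu(\delta+2)$. Write $f:\mathbb P^n\dashrightarrow\mathbb P^2$ for the map induced by $\varphi=P$, and $B$ for its base locus.

Fix $i$ and choose coordinates with $y_0=\ell_i$. Put $H=H_i$ and $m=m_i$. Then $\alpha=A_0\,dy_0+y_0\gamma$ and $P_0=H^mQ$, so
$$\varphi^*\alpha=H^{m-1}\eta,\qquad \eta=A_0(P)\,(mQ\,dH+H\,dQ)+HQ\,\varphi^*\gamma.\tag{8}$$
This holds over any base. Any two of the $H_i$ form a regular sequence, so
$$\varphi^*\alpha=D\omega,\qquad D=\prod_iH_i^{m_i-1}.$$
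The form $\omega$ is integrable because $D$ is a nonzerodivisor. It is projective of degree
$$d+2=\nu(\delta+2)-\sum_i(m_i-1).\tag{9}$$

Let $M\subset\mathbb P(\mathcal A)\times_\Sigma\mathbb P(\mathcal P)$ be the open subscheme where $P$ is a regular sequence and the zeros of $\alpha$ and of $\omega$ have codimension at least two. We obtain a morphism over $\mathbb Q$,
$$\Psi:M\to\mathrm{Fol}_d(\mathbb P^n),\qquad(\sigma,[\alpha],[P])\mapsto[\omega].$$

### 3.2. Good points

Fix $\sigma\in\Sigma(\mathbb C)$.

**Lemma 3.2.** *A Zariski dense set of $\alpha\in\mathcal A_\sigma$ define foliations $\mathcal G$ with the following properties.*

- *(a) All singularities are nondegenerate. At points on three or more of the lines, the linear part is scalar. At all other singularities, the ratio of the eigenvalues is not rational.*
- *(b) Some singularity lies on no invariant algebraic curve.*

*Proof.* Near a point on exactly zero, one or two of the lines, the sections of $\mathcal K_\sigma$ are, respectively,
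$$g_1du+g_2dv,\qquad g_1du+ug_2dv,\qquad vg_1du+ug_2dv.$$
By Lemma 3.1, the 1-jet of $(g_1,g_2)$ at the point can be prescribed freely.

Having a degenerate singularity there, or one with a given rational eigenvalue ratio, is a condition of codimension at least $3$, $2$ and $1$, respectively. The corresponding sets of points have dimension $2$, $1$ and $0$.

At a point on three or more lines, the linear part has three eigenlines and is therefore scalar. It is nonzero for general $\alpha$, because $u\,dv-v\,du$ is a local section of $\mathcal K_\sigma$. So (a) holds outside a countable union of proper subvarieties.

By Jouanolou's theorem [Jo], a very general plane foliation of degree at least two has no invariant algebraic curve. Choose such a foliation of degree $\delta-N$, given by a form $\alpha_1$, with a nondegenerate singularity $p$ off the lines. Put $\alpha_0=\ell_1\cdots\ell_N\,\alpha_1\in\mathcal A_\sigma$. For $\alpha$ in a small ball around $\alpha_0$, the point $p$ continues holomorphically to a singularity $p(\alpha)$.

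For each $j\geq1$, consider those $\alpha$ in the ball for which there is a nonzero homogeneous polynomial $F$ of degree $j$ with
$$F(p(\alpha))=0,\qquad F\mid\alpha\wedge dF.$$
They form a closed analytic set, by the proper mapping theorem. This set does not contain $\alpha_0$: otherwise an irreducible factor of $F$ vanishing at $p$ would define a curve invariant by $\alpha_1$. By Baire's theorem, (a) and (b) hold on a dense subset of the ball. ∎

Every singularity of such a $\mathcal G$ has two smooth transverse separatrices. At a point on at least two lines, any two of those lines will do. At the other points, the Briot–Bouquet theorem gives a smooth separatrix tangent to each eigendirection.

**Lemma 3.3.** *Let $\alpha$ be as in Lemma 3.2. For general $P\in\mathcal P_\sigma$, the following hold.*

1. *The pair $(\varphi,\alpha)$ is tame.*
2. *For each $i$, use the notation of (8). A general point of any component of $\{H=Q=0\}\subset\mathbb C^{n+1}$ lies on no other $H_j$ and satisfies*
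$$dH\wedge dQ\wedge dP_1\wedge dP_2\ne0,\qquad A_0(P)\ne0 .$$
*There is also a point with $H=P_1=P_2=0$ and $dH\wedge dP_1\wedge dP_2\ne0$.*
3. *The zeros of $\omega$ have codimension at least two, and its non-Kupka zeros have codimension at least three.*

*Proof.* Let $H_I^\circ\subset\mathbb P^n$ be the set of points lying on $H_i$ exactly for $i\in I$. If nonempty, it is smooth of codimension $|I|$.

Suppose that the forms $\ell_i$, $i\in I$, are linearly independent. This is automatic for $|I|\le2$. Choose coordinates $y_0,y_1,y_2$ that include them. Put $Q_j=P_j/H_i^{m_i}$ if $y_j=\ell_i$ with $i\in I$. Otherwise put $Q_j=P_j$ and call the index $j$ *free*.

Near $H_I^\circ$, the $Q_j$ trivialize $\mathcal Q_\sigma$. By Lemma 3.1, their 1-jets at any point of $H_I^\circ$ can be prescribed freely. By Bertini's theorem, a general $P$ satisfies:

$(\ast)$ *every subset of $\{Q_0,Q_1,Q_2\}$ vanishes transversally on $H_I^\circ$.*

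We use $(\ast)$ for only finitely many coordinate systems.

*The base locus.* If the $\ell_i$, $i\in I$, are independent, then $B\cap H_I^\circ$ is cut out by the $3-|I|$ free $Q_j$. So it has codimension three in $\mathbb P^n$ or is empty.

If $|I|=3$ and the three lines are concurrent, a nonzero constant vector in their common kernel is a local section of $\mathcal Q_\sigma$. So a general $P$ does not vanish identically on $H_I^\circ$. The strata with $|I|\geq 4$ have codimension at least four.

Thus $P$ is a regular sequence and $B$ has pure codimension three. By $(\ast)$, at a general point of any component of $B$ there are local coordinates on $\mathbb P^n$ in which
$$P=(x_0^{a_0},x_1^{a_1},x_2^{a_2}).\tag{10}$$
Each exponent is $1$ or one of the $m_i$, and the three exponents are pairwise coprime.

We can prescribe a transverse common zero of the free $Q_j$ on $H_\emptyset^\circ$, or on $H_{\{i\}}^\circ$. Such a zero persists under small perturbations, so it exists for general $P$. The first case gives a base point at which (10) holds with $a_0=a_1=a_2=1$. The second gives the last assertion of part 2.

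*Condition (T1).* Let $q\neq0$ and $\overline C=\{[z]:P(z)\in\mathbb Cq\}$. This is a complete intersection of dimension $n-2\geq1$ containing $B$. By [Ha], any two of its irreducible components are joined by a chain in which consecutive components meet in dimension $n-3$.

In the coordinates (10), $\overline C$ is the product of a polydisc and the curve
$$\{x:(x_0^{a_0},x_1^{a_1},x_2^{a_2})=tq\text{ for some }t\}.$$
The monodromy around $t=0$ acts on the sheets by adding $(1,\dots,1)$ in $\prod_{q_j\ne0}\mathbb Z/a_j$. This action is transitive by coprimality.

So $\overline C$ is locally irreducible at a general point of each component of $B$. The intersection of two distinct components of $\overline C$ therefore contains no component of $B$. It follows that $C=\overline C\setminus B$ is connected.

The map $\varphi^{-1}(q)\to C$ is a covering of degree $\nu$. Near the base point with all $a_j=1$, a point $z$ with $x=tq$ has the preimages $t^{-1/\nu}z$. A loop around $t=0$ permutes them transitively, and $\varphi$ is a submersion at each of them. This proves (T1).

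*Conditions (T2) and (T3).* Let $p\in\operatorname{Sing}\mathcal G$, and let $z$ be a general point of a component of $f^{-1}(p)$. Then $z\in H_I^\circ$ with $|I|\le2$, and $p\in\ell_i$ for $i\in I$. Choose $y_0,y_1$ vanishing at $p$ and including these $\ell_i$. By $(\ast)$,
$$(P_0/P_2,\ P_1/P_2)=(x_1^{a_1},x_2^{a_2})$$
in suitable coordinates at $z$, with exponent $1$ for each free index.

We may replace each free target coordinate by the equation of a smooth separatrix, so that the two axes are transverse separatrices. After the corresponding change in the source, the displayed form is preserved. Call the resulting target coordinates $(u,v)$, and put $s=\nu^{-1}\log y_2$ near $y_2=1$. By Lemma 3.2(a), $(s,u,v)$ is an adapted chart. This proves (T2).

At the singularity of Lemma 3.2(b), the eigenvalue ratio is not rational and the separatrices are not algebraic. The cone over either separatrix is then Zariski dense, which gives (T3).

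*Part 2.* By $(\ast)$, $Q$ does not vanish identically on any $H\cap H_j$. So every component of $\{H=Q=0\}$ meets the cone over $H^\circ_{\{i\}}$.

At a point of this stratum, impose $Q=0$ and $dH\wedge dQ\wedge dP_1\wedge dP_2=0$. Because $n+1\geq4$, these conditions have codimension at least two in the space of 1-jets. For general $P$, they therefore hold only in codimension at least two in $H$. This gives the first inequality.

In particular, $(P_1,P_2)$ is dominant on each component of $\{H=Q=0\}$. Since $A_0|_{y_0=0}\not\equiv0$, the second inequality follows.

*Part 3.* The set $B$ has codimension three. At a general point of each component of $f^{-1}(\operatorname{Sing}\mathcal G)$, formula (5) shows that $\omega$ has a Kupka singularity, since $\lambda(0)/a_1+\mu(0)/a_2\ne0$. Every intersection $H_i\cap H_j$ is contained in $B\cup f^{-1}(\operatorname{Sing}\mathcal G)$.

Consider the remaining points. At such a point of $H_\emptyset^\circ$, the vanishing of $f^*\alpha$ imposes $n$ independent conditions on the 1-jet of $P$. So a general $P$ gives only finitely many zeros there.

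At such a point of $H^\circ_{\{i\}}$ we have $A_0(P)\neq0$. By (8), $\eta$ vanishes only where $Q=0$, and there
$$d\eta=(m-1)A_0(P)\,dQ\wedge dH.$$
By part 2, this is nonzero outside a set of codimension three. ∎

Call a point of $M(\mathbb C)$ *good* if it satisfies the conclusions of Lemmas 3.2 and 3.3. For every $\sigma\in\Sigma(\mathbb C)$, good points are Zariski dense in $\mathbb P(\mathcal A_\sigma)\times\mathbb P(\mathcal P_\sigma)$.

## 4. The arrangement persists under deformation

Fix a good point and a small extension $\Lambda'\to\Lambda$.

**Lemma 4.1.** *Let $\varphi'^*\alpha'=D'\omega'$ be a deformation of $\varphi^*\alpha=D\omega$ over $\Lambda'$. Fix $i$ and put $m=m_i$. Suppose that $\ell_i,H_i$ have deformations $\ell_\Lambda,H_\Lambda$ over $\Lambda$ such that $\ell_\Lambda$ is invariant by $\alpha_\Lambda$ and $H_\Lambda^m$ divides $\ell_\Lambda(P_\Lambda)$. Then $\ell_\Lambda,H_\Lambda$ have lifts to $\Lambda'$ with the same two properties.*

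*Proof.* Choose any lifts $\ell',H'$. After linear coordinate changes over $\Lambda'$, assume that $\ell'=y_0$ and that $H'$ is a coordinate $x$. Write
$$P_0'=x^mQ'+\varepsilon r,\qquad \alpha'=A_0'\,dy_0+y_0\gamma'+\varepsilon\zeta,$$
where $r\in S$ has degree $\nu$ and $\zeta$ is a 1-form in $y_1,y_2$ alone. We must adjust the lifts so that $r=0$ and $\zeta=0$.

Define $\eta'$ by the formula in (8). Then
$$\varphi'^*\alpha'=x^{m-1}\eta'+\varepsilon\bigl(A_0(P)\,dr+r\,\varphi^*\gamma+\varphi^*\zeta\bigr).$$

Work near a general point $z$ of any component of $\{x=Q=0\}$. Over $\Lambda$ we have $x^{m-1}\eta_\Lambda=D_\Lambda\omega_\Lambda$. So $D_\Lambda/x^{m-1}$ is holomorphic wherever $\omega\ne0$. By Hartogs' theorem it is holomorphic near $z$. Lift it to a function $u'$ over $\Lambda'$. Then
$$D'=x^{m-1}u'+\varepsilon g,\qquad u'\omega'=\eta'+\varepsilon\chi$$
with $g$ and $\chi$ holomorphic. Comparing the two expressions for $\varphi'^*\alpha'$ gives
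$$A_0(P)\,dr+r\,\varphi^*\gamma+\varphi^*\zeta=x^{m-1}\chi+g\,\omega.\tag{11}$$

By Lemma 3.3(2), $A_0(P)$ is a unit at $z$, and there are local coordinates $(x,Q,P_1,P_2,w)$. The fields $\partial_{w_l}$ and $\xi=x\partial_x-mQ\partial_Q$ are vertical. Evaluating (11) on them gives
$$\partial_{w_l}r\in(x^{m-1}),\qquad \xi(r)\in x^{m-1}(x,Q).$$
The field $\xi$ multiplies $x^aQ^j$ by $a-mj$. For $a\le m-1$, this vanishes only when $a=j=0$. Therefore
$$r\equiv r_0(P_1,P_2)\pmod{x^{m-1}(x,Q)}\tag{12}$$
near $z$, for some holomorphic function $r_0$. Formulas (11) and (12) hold for every choice of lifts. We now improve that choice.

*Adjusting the line.* By (12), $dr\wedge dP_1\wedge dP_2$ pulls back to zero on the hyperplane $\{x=0\}$. Near the last point provided by Lemma 3.3(2), it follows that $r|_{x=0}=l(P_1,P_2)$ for a holomorphic germ $l$ at $0\in\mathbb C^2$.

The polynomials $r,P_1,P_2$ have the same degree, so Euler's identity shows that $l$ is linear. Replace $\ell'$ by $y_0-\varepsilon l(y_1,y_2)$. The new $r$ vanishes on $\{x=0\}$.

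*Adjusting the hyperplane.* Now $r_0=0$ in (12), on every component of $\{x=Q=0\}$. The ideal $(x,Q)$ is radical, since it defines a generically reduced complete intersection. Hence
$$r=x^{m-1}(LQ+xQ_1)$$
with $L$ linear and $Q_1$ homogeneous of degree $\nu-m$. This gives
$$P_0'=\Bigl(x+\frac{\varepsilon L}m\Bigr)^m(Q'+\varepsilon Q_1).$$
After changing $H'$ and $Q'$ accordingly, we have $r=0$.

*Invariance.* Pull (11) back to $\{x=0\}$. By (8), $\omega$ pulls back to zero, so $\varphi^*\zeta$ does too. The map $(P_1,P_2)$ is dominant on $\{x=0\}$. Hence $\zeta=0$. ∎

**Proposition 4.2.** *The morphism $\Psi$ is smooth at every good point.*

*Proof.* We check the infinitesimal lifting criterion. Take a $\Lambda$-point of $M$ centred at the good point, and a lift $[\omega']\in\mathrm{Fol}_d(\mathbb P^n)(\Lambda')$ of its image. Theorem 2.2 gives lifts with $\varphi'^*\alpha'=D'\omega'$. Lemma 4.1 then gives invariant lines $\ell_i'$ and hyperplanes $H_i'$ such that $H_i'^{\,m_i}$ divides $\ell_i'(P')$.

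Suppose that $\ell_i,\ell_j,\ell_l$ meet at $p$. The $\Lambda'$-points $\ell_i'\cap\ell_j'$ and $\ell_i'\cap\ell_l'$ are zeros of $\alpha'$, since each lies on two transverse invariant lines. As $p$ is a nondegenerate singularity, Hensel's lemma shows that $\alpha'$ has exactly one zero reducing to $p$. The two points therefore coincide, and $\det(\ell_i',\ell_j',\ell_l')=0$.

Apply to the target an element of $\mathrm{GL}_3(\Lambda')$, congruent to the identity modulo $\varepsilon$, that restores the standard frame. This leaves $\varphi'^*\alpha'$ unchanged and produces a $\Lambda'$-point of $M$ lifting the given $\Lambda$-point.

Its image is $[\omega'']$, where $D''\omega''=D'\omega'$ and $D''=\prod H_i'^{\,m_i-1}$. Write $D''=D'+\varepsilon g$ and $\omega''=\omega'+\varepsilon\chi$. Then $g\omega+D\chi=0$. The coefficients of $\omega$ are coprime, so $D$ divides $g$. By degrees, $g=cD$ with $c\in\mathbb C$. Thus $\chi=-c\omega$ and $[\omega'']=[\omega']$. ∎

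**Proposition 4.3.** *A good point is the only complex point in its fibre under $\Psi$.*

*Proof.* Let $(\sigma,[\alpha],[P])$ be good. Suppose that $(\hat\sigma,[\hat\alpha],[\hat P])\in M(\mathbb C)$ gives the same foliation $\mathcal F=f^*\mathcal G=\hat f^*\hat{\mathcal G}$.

The general fibre of $f$ is irreducible and tangent to $\mathcal F$. Suppose that $\hat f$ does not contract it. Then the images of these fibres are algebraic curves, invariant by $\hat{\mathcal G}$, that cover a dense subset of $\mathbb P^2$.

By Darboux's theorem [Jo], a plane foliation with infinitely many invariant algebraic curves has a rational first integral. So $\hat{\mathcal G}$, and hence $\mathcal F$, has one. It is constant on the general fibres of $f$ and descends to a first integral of $\mathcal G$. This contradicts Lemma 3.2(b).

Hence $\hat f=g\circ f$ for a rational map $g=(g_0:g_1:g_2)$, where the $g_j$ have no common factor. Since $\varphi$ is flat, the $g_j(P)$ have no common factor either. So $\hat P$ is a constant multiple of $g(P)$. By degrees, $g$ is linear, and it is invertible because $\hat f$ is dominant.

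The forms $g^*\hat\alpha$ and $\alpha$ have isolated zeros on $\mathbb P^2$ and define the same foliation, so they are proportional. Comparing the zero divisors of their pull-backs gives
$$\sum(m_i-1)\hat H_i=\sum(m_i-1)H_i.$$
The $m_i$ are distinct, so $\hat H_i=H_i$ for all $i$.

By Lemma 3.3(2), $f(H_i)$ is dense in $\ell_i$. Therefore $g(\ell_i)=\hat\ell_i$. In particular, $g$ fixes the standard frame, so $g$ is the identity. The two points of $M$ coincide. ∎

## 5. Proofs of the main results

**Proof of Theorem A.** By Propositions 4.2 and 4.3, $\Psi$ is smooth of relative dimension zero at every good point. Let $M^\circ\subset M$ be the étale locus of $\Psi$. It is open, is defined over $\mathbb Q$, and contains all good points. In particular, it surjects onto $\Sigma$.

The first projection
$$M^\circ\times_{\mathrm{Fol}_d(\mathbb P^n)}M^\circ\to M^\circ$$
is étale, and the diagonal is open and closed in its source. The complement of the diagonal therefore has open image. By Proposition 4.3, this image contains no good point. Good points are dense, so the complement is empty.

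Thus $\Psi|_{M^\circ}$ is an étale monomorphism, hence an open immersion. Let $U$ be its image, and let $\pi$ be the composition
$$U\cong M^\circ\longrightarrow\Sigma=\mathcal R\times\mathcal H\longrightarrow\mathcal R\longrightarrow X .$$
Each arrow is surjective. Each is the restriction to an open subscheme of a Zariski locally trivial bundle whose fibre is an affine space or a product of projective spaces. This proves that $\pi$ is smooth and surjective and satisfies assertion 1. Assertion 2 follows from Lemma 3.3(3).

It remains to obtain every large degree $d$. Fix $\delta\ge\max(\delta_0,N+2)$, which does not depend on the $m_i$. For each $m_1\in\{2,\dots,\delta+3\}$, define
$$m_{i+1}=1+(\delta+2)\,m_1\cdots m_i\qquad(1\le i<N).$$
These integers are pairwise coprime, and $\sum(m_i-1)\equiv m_1-1\pmod{\delta+2}$.

Given $d$, one of these finitely many tuples makes
$$\nu=\frac{d+2+\sum(m_i-1)}{\delta+2}$$
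an integer. For large $d$, this $\nu$ exceeds the required bounds for all the tuples. By (9), the construction then has degree $d$. ∎

**Proof of Corollary B.** The morphism $\pi_{\mathbb C}$ is open and surjective with irreducible fibres. It therefore induces a bijection between the irreducible components of $U_{\mathbb C}$ and those of $X_{\mathbb C}$, and this bijection is Galois equivariant.

By Theorem A(1), the component of $U_{\mathbb C}$ over a component $X_j$ is birational to $X_j\times\mathbb P^r$, with reduced structures understood. Its closure is a component of $\mathrm{Fol}_d(\mathbb P^n)$, because $U$ is open.

For statement 1, choose a model over a number field of a nonempty affine open subset of $V$. Let $X$ be this model, viewed as a $\mathbb Q$-scheme. One component of $X_{\mathbb C}$ is birational to $V_{\mathbb C}$. If $V$ is a curve of positive genus, the resulting component of $\mathrm{Fol}_d(\mathbb P^n)$ dominates $V_{\mathbb C}$ and so is not unirational.

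For statement 2, take $X=\operatorname{Spec}K$.

For statement 3, replace $X$ by an affine neighbourhood of $x$ and apply both parts of Theorem A. Taking $X=\operatorname{Spec}\mathbb Q[a,b]/(ab)$ gives a foliation that satisfies the hypothesis of [CLP, Conjecture 6.1] and lies on two components. Taking $X=\operatorname{Spec}\mathbb Q[a]/(a^2)$ gives one that lies on a single, generically non-reduced component. ∎
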